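# Smile Calibration of Path-Dependent and Hybrid Models with Price Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence for the McKean–Vlasov equations that calibrate path-dependent, hybrid and multi-asset models to option smiles. In these models the unknown leverage function may drive the very factors on which it is conditioned, and the market data may be unattainable. We show that for arbitrary local volatility data there is a global weak solution in which every option is priced correctly, except where the calibrating parameter has reached the end of its admissible range. A maximum principle then gives exact calibration. In particular, every continuous path-dependent volatility with a positive floor and natural growth, including the floored Guyon–Lekeufack model, can be calibrated exactly to every bounded nondegenerate local volatility. We also obtain exact calibration with stochastic interest rates under an explicit condition, and joint calibration of leverage and correlation to several smiles. The construction feeds the current pricing error back into the model. Its convergence rests on an inequality expressing that paths linger where diffusion is slow.

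## 1 Calibration under Feedback

A model for exotic derivatives is expected to reproduce the prices of European options. These prices are summarized by a local volatility $\sigma^*(t,x)$ (Dupire, 1994). The usual way to impose them on a richer model with volatility $\varphi_t$ is to insert a *leverage function* $\Lambda$,
$$
dS_t/S_t=\sqrt{\Lambda(t,S_t)}\,\varphi_t\,dW_t,\tag{1.1}
$$
and, following the projection formula of Gyöngy (1986), to require
$$
\Lambda(t,x)\,\mathsf E[\varphi_t^2\mid S_t=x]=\sigma^*(t,x)^2.\tag{1.2}
$$
Together, (1.1) and (1.2) form a McKean–Vlasov equation. It is routinely simulated with the particle method of Guyon and Henry-Labordère (2012). Its solvability is a recognized open problem, because conditional expectations are not continuous under weak convergence.

The mathematical literature has concentrated on an *exogenous* factor $\varphi$. Abergel and Tachet (2010) obtained a short-time perturbative result. Jourdain and Zhou (2020) treated finitely many regimes under a condition on their range, and Mustapha (2024) obtained strong well-posedness under a small-range condition. Lacker, Shkolnikov and Zhang (2020) constructed stationary solutions. Related equations with modified or regularized coefficients were solved by Djete (2022) and Bayer et al. (2024).

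Several of the calibration equations used in practice have a more involved structure.

(a) In *path-dependent volatility* models (Hobson and Rogers, 1998; Guyon, 2014a; Guyon and Lekeufack, 2023), $\varphi_t$ is a functional of past returns and past realized variance. The law of the factor then depends on the unknown $\Lambda$, and a single Brownian motion drives the whole system. Nutz and Riveros Valdevenito (2024) proved well-posedness of the Guyon–Lekeufack model *without* a leverage function.

(b) In *hybrid* models with stochastic interest rates (Guyon and Henry-Labordère, 2012), the right side of (1.2) acquires a law-dependent correction and need not stay positive.

(c) In *multi-asset* models, leverage functions and a local correlation are fitted together to the smiles of the assets and of an index or cross rate (Guyon and Henry-Labordère, 2013; Guyon, 2014b). These smiles can be mutually inconsistent.

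To our knowledge, existence has not been established for any of these three equations. Optimal transport (Guo, Loeper and Wang, 2022) does produce calibrated models, but their coefficients depend on the whole state and do not have the prescribed form.

We treat (a), (b) and (c) within one framework. We raise the calibrating parameter where the model's call price is too low and lower it where the price is too high. As the gain of this feedback grows, the parameter might oscillate, and the limit would then leave the model class. We rule this out by comparing two inequalities. Diffusing paths spend *less* than their share of time where the parameter is high, whereas the feedback places *more* than its share of mass there.

The outcome is a global solution for arbitrary data (Theorem 1) and a criterion for exactness (Theorem 2). Problem (a) is solved with no smallness or compatibility condition (Theorem 3). Problems (b) and (c) are solved exactly under explicit conditions, and up to saturation of the parameter otherwise (Corollaries 1 and 2). All solutions start from a deterministic state.

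Our tools have well-known ancestors. We use relaxed controls (El Karoui, Nguyen and Jeanblanc-Picqué, 1987) and compensated compactness (Murat, 1978; Tartar, 1979). The $L^2$ bound in Lemma 1 is a one-dimensional form of the estimates of Krylov (1980) and Pierre and Schmitt (1997). Testing a monotone feedback against derivatives of its input is the multiplier idea of Popov (1961) and Zames and Falb (1968).

Section 2 defines the models and the feedback scheme. Section 3 analyzes oscillating diffusion coefficients, and Section 4 proves existence and exactness. Section 5 treats path-dependent volatility, and Section 6 treats stochastic rates and coupled smiles. Section 7 closes with a discussion.

## 2 Price Feedback Models

Fix $T>0$. Write $\mathcal D_s=(s,T)\times(0,\infty)$, $\mathcal D=\mathcal D_0$ and $\Omega=C([0,T],\mathbb R^d)$. A functional of $(t,\omega,\ell)\in[0,T]\times\Omega\times[0,1]^m$ is called *regular* if it is continuous and depends on $\omega$ only through $\omega_{\cdot\wedge t}$. The letter $K$ denotes constants that may change from line to line. Subscripts $t$ and $x$ on functions on $\mathcal D$ denote derivatives.

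### 2.1 Smiles and Numeraires

We calibrate $m$ smiles with $m$ Borel functions $\lambda_k:[0,T]\times(0,\infty)\to[0,1]$. The state solves
$$
dZ_t=b(t,Z,L_t)\,dt+\Sigma(t,Z,L_t)\,dW_t,\qquad Z_0=z_0,\qquad L^k_t=\lambda_k(t,X^k_t),\tag{2.1}
$$
where $X^k$ is the underlying of the $k$-th smile.

**Definition 1.** Equation (2.1) is a *calibration family* if the following hold.

(A1) The coefficients $b$ and $\Sigma$ are regular, and $|b|+|\Sigma|\le K(1+\sup_{s\le t}|\omega_s|)$.

(A2) We have $X^k=A^k/N^k$, where $A^k_t=A_k(Z_t)$ and $N^k_t=N_k(Z_t)$ for positive $C^2$ functions with $N_k(z_0)=1$. Itô's formula gives
$$
dA^k=A^k\,\alpha_k\cdot dW,\qquad dN^k=N^k(\nu_k\cdot dW-r_k\,dt),\tag{2.2}
$$
where $\alpha_k,\nu_k,r_k$ are bounded and regular, and $r_k$ does not depend on $\ell$.

(A3) The variance of $X^k$ has the form
$$
u_k:=|\alpha_k-\nu_k|^2=v_k+\ell_kw_k,
$$
where $v_k\ge c>0$ and $w_k>0$ are regular and depend on $\ell$ only through $\ell_1,\dots,\ell_{k-1}$.

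The matrix $\Sigma$ may be degenerate. Apart from (A2) and (A3), the dependence of $b$ and $\Sigma$ on $\ell$ is arbitrary. The model's call prices are
$$
C_k(t,x)=\mathsf E\,(A^k_t-xN^k_t)^+ .
$$
Taking $N=1$ gives an ordinary call. A second asset in the role of $N$ gives a call on a cross rate, and a normalized discount factor gives a call under stochastic rates.

For each $k$ the market supplies a Borel function $\sigma_k^*$ that lies between two positive constants. We put $C_k^*(t,x)=\mathsf E(Y_t-x)^+$, where $Y$ is a weak solution of $dY=Y\sigma_k^*(t,Y)\,dB$ with $Y_0=A_k(z_0)$. Such a solution exists by Krylov (1980, Section 2.6).

**Definition 2.** A weak solution of (2.1) is *calibrated up to saturation* if, for every $k$,
$$
\lambda_k=1\ \text{ on }\{C_k<C_k^*\},\qquad \lambda_k=0\ \text{ on }\{C_k>C_k^*\}.\tag{2.3}
$$
It is *exact* for the $k$-th smile if $C_k=C_k^*$.

Thus an option can be mispriced only where the corresponding parameter is already pushing as hard as it can. Some such relaxation is unavoidable. For example, an index that contains a lognormal stock has a right tail at least as heavy as that stock's. It cannot match a flat smile with a smaller volatility.

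### 2.2 The Feedback Scheme

Let $F$ be smooth and nondecreasing, with $F=0$ on $(-\infty,-1]$ and $F=1$ on $[1,\infty)$. For $n\ge1$ put $h=n^{-4}$ and
$$
\lambda_k^n(t,x)=F\Big(n\big[C_k^*(t,x)-C_k^n((t-h)^+,x)\big]\Big),\tag{2.4}
$$
where $C^n_k$ is the call price under the solution $Z^n$ of (2.1) with $\lambda=\lambda^n$.

The delay makes this definition recursive. The law of $Z^n$ on $[0,jh]$ determines $\lambda^n$ as a continuous function up to time $(j+1)h$. Equation (2.1) then has continuous coefficients of linear growth. Skorokhod's existence theorem (Ikeda and Watanabe, 1989, Chapter IV.2), applied with the given initial segment, extends $Z^n$ to $[0,(j+1)h]$.

By (A1) and (A2), the laws of $Z^n$ are tight. All moments of the suprema of $|Z^n|$, $A^k$, $N^k$ and $1/N^k$ are bounded uniformly in $n$. Moreover,
$$
|(A_t-xN_t)^+-(A_s-xN_s)^+|\le|A_t-A_s|+(X_t\vee X_s)|N_t-N_s|,
$$
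so $|C_k^n(t,x)-C_k^n(s,x)|\le K|t-s|^{1/2}$. Consequently,
$$
\sup_{\mathcal D}\big|\lambda_k^n-F\big(n[C_k^*-C_k^n]\big)\big|\le K/n.\tag{2.5}
$$

## 3 Oscillating Diffusion Coefficients

Throughout this section we consider one smile and drop its index, except in $\ell_k$.

### 3.1 Weighted Densities

For a process $\xi$, define a measure $p[\xi]$ on $\mathcal D$ by
$$
\int\psi\,dp[\xi]=\mathsf E\int_0^TN_t\,\xi_t\,\psi(t,X_t)\,dt.
$$
We use the same symbol for its density when there is one. The ratio $p[\xi]/p[1]$ is the conditional expectation of $\xi_t$ given $X_t=x$ under the weight $N_t$. We denote it by $\mathsf E^N[\xi\mid x]$.

We shall repeatedly use the identity
$$
\int\psi\,H_tH_{xx}=-\int\psi_x\,H_tH_x+\frac12\int\psi_t\,H_x^2,\qquad\psi\in C_c^\infty.\tag{3.1}
$$
For smooth $H$ it follows from two integrations by parts. By mollification it holds whenever $H_t,H_x,H_{xx}\in L^2_{\rm loc}$.

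**Lemma 1.** *Let $A,N$ satisfy (2.2) with bounded progressively measurable $\alpha,\nu,r$, and let $u=|\alpha-\nu|^2$. Let $\Phi$ be $\mathcal F_s$-measurable with $0\le\Phi\le1$. Put*
$$
H(t,x)=\mathsf E[\Phi\,(A_t-xN_t)^+],\qquad e^\Phi(t,x)=\mathsf E[\Phi\,r_tN_t1_{\{X_t>x\}}].
$$
*Then, in the sense of distributions on $\mathcal D_s$,*
$$
H_{xx}=p[\Phi],\qquad H_t=\tfrac12x^2p[\Phi u]+x\,e^\Phi.\tag{3.2}
$$
*If $u\ge c>0$, then $p[1]\in L^2_{\rm loc}(\mathcal D)$, with local bounds that depend only on $c$, $T$ and the bounds on $\alpha,\nu,r$.*

*Proof.* The first identity is immediate. For the second, take $\psi\in C_c^\infty(\mathcal D_s)$ and apply Itô's formula to $\int\psi(t,x)(A_t-xN_t)^+dx$. Its drift is
$$
\int\psi_t(t,x)\,(A_t-xN_t)^+dx+r_tN_t\int\psi(t,x)\,x\,1_{\{X_t>x\}}dx+\tfrac12N_tX_t^2u_t\,\psi(t,X_t).
$$
The process vanishes at times $s$ and $T$. Multiplying by $\Phi$ and taking expectations gives (3.2).

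Now let $\Phi=1$, $s=0$ and $0\le\psi\in C_c^\infty(\mathcal D)$. Near the support of $\psi$, (3.2) shows that $H_{xx}\ge0$ and $H_t\ge c_1H_{xx}-c_2$ with $c_1>0$. It also shows that $H_t$ and $H_{xx}$ have bounded total variation there. Furthermore $|H_x|\le\sup_t\mathsf EN_t$. These properties pass to mollifications $H^\varepsilon$, so (3.1) gives
$$
c_1\int\psi\,(H^\varepsilon_{xx})^2\le\int\psi\,H^\varepsilon_tH^\varepsilon_{xx}+c_2\int\psi\,H^\varepsilon_{xx}\le K.
$$
Let $\varepsilon\to0$. $\square$

We write $e$ for $e^\Phi$ when $\Phi=1$. Applied to the market model, Lemma 1 gives Dupire's equation:
$$
p^*:=C^*_{xx}\in L^2_{\rm loc},\qquad C_t^*=\tfrac12x^2\sigma^{*2}p^*.\tag{3.3}
$$

### 3.2 Paths Linger Where Diffusion Is Slow

Consider continuous processes $Z^n$ with controls $L^n$, defined under probabilities $\mathsf P_n$. Let $\eta_n$ be the image of $dt\otimes\mathsf P_n$ under $(t,Z^n,L^n_t)$. Let $\mathcal G$ be the $\sigma$-field on $[0,T]\times\Omega\times[0,1]^m$ generated by $(t,\omega_{\cdot\wedge t})$. We assume the following.

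(S1) The measures $\eta_n$ converge weakly to $\eta$. The $k$-th control is $\lambda^n(t,X^n_t)$, where $\lambda^n\to\lambda$ weak-$*$ in $L^\infty(\mathcal D)$.

(S2) The processes $A(Z^n),N(Z^n)$ satisfy (2.2) with bounded coefficients and a common bounded regular $r(t,\omega)$. Their variance is a regular functional $u_n\le u:=v+\ell_kw$, and $u_n\to u$ uniformly on compact sets. Here $v\ge0$ and $w>0$ are regular.

(S3) Along $(Z^n,L^n)$, the fourth moments of $A$, $N$ and $u$ are bounded uniformly in $n$ and $t$. The densities $p_n[1]$ and $p_n[u_n]$ are bounded in $L^2_{\rm loc}$.

(S4) The functionals $v$ and $w$ agree $\eta$-a.e. with $\mathcal G$-measurable functions.

The laws of $Z^n$ converge to some $\mathsf P$, and the $(t,\omega)$-marginal of $\eta$ is $dt\otimes\mathsf P$. In the limit we define $p[\xi]$ by $\int\psi\,dp[\xi]=\int N_t\xi\,\psi(t,X_t)\,d\eta$. For bounded continuous $\xi$, (S1)–(S3) give
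$$
p_n[\xi]\rightharpoonup p[\xi],\qquad p_n[\xi u_n]\rightharpoonup p[\xi u]\qquad\text{weakly in }L^2_{\rm loc}.\tag{3.4}
$$
In particular $p[1]$ is absolutely continuous, so $\lambda(t,X_t)$ is well defined $\eta$-a.e.

There are now two candidates for the limiting parameter. The function $\lambda$ averages $\lambda^n$ with respect to Lebesgue measure. The function $\hat\ell=\eta[\ell_k\mid\mathcal G]$ is the average experienced by a path. The next lemma orders them.

**Lemma 2.** *Under (S1)–(S4), $\hat\ell\le\lambda(t,X_t)$ holds $\eta$-a.e.*

*Proof. Step 1: a product converges.* Fix $s<T$ and a continuous function $\Phi:\Omega\to[0,1]$ of $\omega_{\cdot\wedge s}$. Let $H^n$ and $e_n^\Phi$ be as in Lemma 1, and define $H$ and $e^\Phi$ likewise under $\mathsf P$.

We have $H^n\to H$ pointwise. These functions are convex in $x$ with bounded slopes, so $H^n_x\to H_x$ a.e. and in $L^2_{\rm loc}$. Also $e_n^\Phi\to e^\Phi$ boundedly wherever $\mathsf P(X_t=x)=0$, hence in $L^2_{\rm loc}$. By (3.2) and (3.4), $H_t^n$ and $H^n_{xx}$ converge weakly in $L^2_{\rm loc}(\mathcal D_s)$.

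The right side of (3.1) therefore converges, so $H_t^nH^n_{xx}\to H_tH_{xx}$ in distributions. We subtract $xe_n^\Phi H^n_{xx}$, which converges to $xe^\Phi H_{xx}$, and obtain
$$
p_n[\Phi u_n]\,p_n[\Phi]\longrightarrow p[\Phi u]\,p[\Phi]\qquad\text{in distributions on }\mathcal D_s.\tag{3.5}
$$

*Step 2: a weighted inequality.* Fix positive rationals $v^\circ,w^\circ,\varepsilon$. Let $\chi$ be a continuous $[0,1]$-valued function of $(v,w)$. Choose it equal to $1$ when $v\le v^\circ$ and $w\le w^\circ$, and equal to $0$ unless $v\le v^\circ+\varepsilon$ and $w\le w^\circ+\varepsilon$. Put
$$
U_n=v^\circ+\varepsilon+\lambda^n(w^\circ+\varepsilon),\qquad U=v^\circ+\varepsilon+\lambda(w^\circ+\varepsilon).
$$
The density $p_n[\Phi\chi u_n]$ is at most $U_n\,p_n[\Phi]$ and at most $p_n[\Phi u_n]$. Hence, for every $\theta>0$,
$$
2\theta\,p_n[\Phi\chi u_n]\le\theta^2U_n+p_n[\Phi u_n]\,p_n[\Phi].
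$$
Each term converges in distributions, by (3.4), (S1) and (3.5). Passing to the limit and optimizing over rational $\theta$ gives
$$
p[\Phi\chi u]^2\le U\,p[\Phi u]\,p[\Phi]\qquad\text{a.e. on }\mathcal D_s.\tag{3.6}
$$

*Step 3: general weights.* Consider the functions $\Psi$ with values in $[0,1]$ for which (3.6) holds a.e. on $\mathcal D$ with $\Psi$ in place of $\Phi$. This class is closed under $\eta$-a.e. convergence, because the three densities then converge in $L^1$.

By Step 2, the class contains every sum $\sum_j1_{(t_j,t_{j+1}]}(t)\Phi_j(\omega)$ over a partition of $[0,T]$, where $\Phi_j$ is a continuous $[0,1]$-valued function of $\omega_{\cdot\wedge t_j}$. Refining the partition, we see that it contains every continuous $[0,1]$-valued function of $(t,\omega_{\cdot\wedge t})$. By density, it contains every $\mathcal G$-measurable one.

Let $\hat u=v+\hat\ell w$, which equals $\eta[u\mid\mathcal G]$ by (S4). Take
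$$
\Psi=1\{v\le v^\circ,\ w\le w^\circ,\ \hat u>U(t,X_t)\}.
$$
Since $\Psi\chi=\Psi$, inequality (3.6) gives $p[\Psi u]\le U\,p[\Psi]$. Integration over $\mathcal D$ yields
$$
\int N_t\,\Psi\,(\hat u-U(t,X_t))\,d\eta\le0,
$$
so $\Psi=0$ a.e. This holds for all positive rationals $v^\circ,w^\circ,\varepsilon$. Therefore $v+\hat\ell w\le v+\lambda(t,X_t)w$ a.e., and the claim follows because $w>0$. $\square$

Two further relations turn this inequality into the absence of oscillations.

**Lemma 3.** *Assume (S1)–(S4), and suppose that a.e. on $\mathcal D$*
$$
p[\ell_k]\ge\lambda\,p[1],\qquad p[\ell_ku]=\lambda\,p[u].\tag{3.7}
$$
*Then $\ell_k=\lambda(t,X_t)$ holds $\eta$-a.e.*

*Proof.* Abbreviate $\lambda(t,X_t)$ to $\lambda$. The first relation gives $\int N_t(\hat\ell-\lambda)\,d\eta\ge0$, so $\hat\ell=\lambda$ by Lemma 2. The second relation gives
$$
0=\int N_t(\ell_k-\lambda)\,u\,d\eta=\int N_t(\ell_k-\lambda)(v+\lambda w)\,d\eta+\int N_t(\ell_k-\lambda)^2w\,d\eta.
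$$
The first integral on the right vanishes after conditioning on $\mathcal G$. Hence the second vanishes as well. $\square$

## 4 Calibration to Arbitrary Smiles

### 4.1 Existence

We now show that the feedback (2.4) supplies both relations in (3.7).

**Theorem 1.** *For every calibration family and all market data $\sigma_1^*,\dots,\sigma_m^*$, there are Borel functions $\lambda_1,\dots,\lambda_m$ and a weak solution of (2.1) on $[0,T]$ that is calibrated up to saturation. At a.e. point of $\{C_k=C_k^*\}$ where $p_k^*>0$,*
$$
\mathsf E^{N^k}[v_k\mid x]+\lambda_k(t,x)\,\mathsf E^{N^k}[w_k\mid x]=\sigma_k^*(t,x)^2-\frac{2e_k(t,x)}{x\,p_k^*(t,x)}.\tag{4.1}
$$

*Proof.* Take the scheme (2.4). Pass to a subsequence along which $\eta_n\to\eta$ weakly and each $\lambda_k^n\to\lambda_k$ weak-$*$. Conditions (S1)–(S3) hold for every $k$ with $u_n=u_k$, by Section 2.2 and Lemma 1.

We prove by induction on $k$ that
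$$
\ell_k=\lambda_k(t,X_t^k)\qquad\eta\text{-a.e.}\tag{4.2}
$$
If (4.2) holds for all smaller indices, then (A3) implies (S4) for the index $k$. By Lemma 3, it remains to verify (3.7).

Drop the index, and put $D^n=C^*-C^n$. This converges pointwise and boundedly to $D=C^*-C$, where $C$ is the call price under $\mathsf P$. The derivatives $D^n_t$ and $D^n_{xx}$ converge weakly in $L^2_{\rm loc}$. Note also that
$$
\lambda^np_n[1]=p_n[\ell_k]\rightharpoonup p[\ell_k],\qquad\lambda^np_n[u]=p_n[\ell_ku]\rightharpoonup p[\ell_ku].
$$

*Away from the contact set.* On $\{D\ne0\}$, (2.5) shows that $\lambda^n\to1_{\{D>0\}}$ pointwise. Hence $\lambda=1_{\{D>0\}}$ a.e. on this set, and both relations in (3.7) hold there with equality.

*On the contact set.* Let $\mathcal Z=\{D=0\}$. The derivatives of a Sobolev function vanish a.e. on its level sets, so $D_t=D_x=D_{xx}=0$ a.e. on $\mathcal Z$. By (3.2), a.e. on $\mathcal Z$,
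$$
p[1]=p^*,\qquad\tfrac12x^2p[u]+xe=C_t^*.\tag{4.3}
$$
Define
$$
G_n(y)=n^{-1}\int_{-\infty}^{ny}F(z)\,dz.
$$
This function is smooth and convex, and $|G_n(y)-y^+|\le1/n$. By (2.5), $\lambda^n-G_n'(D^n)\to0$ uniformly.

First we differentiate in time. Since $G_n'(D^n)D_t^n=\partial_tG_n(D^n)$, the weak limit of $\lambda^nD_t^n$ is $\partial_tD^+$, which vanishes a.e. on $\mathcal Z$. By (3.2) and the strong convergence of $e_n$, the same limit equals
$$
\lambda C_t^*-\tfrac12x^2p[\ell_ku]-\lambda xe.
$$
Comparison with (4.3) gives $p[\ell_ku]=\lambda p[u]$ on $\mathcal Z$.

Next we differentiate in the strike. The weak limit of $\lambda^nD^n_{xx}$ is $j:=\lambda p^*-p[\ell_k]$. Convexity gives $\partial_{xx}G_n(D^n)\ge G_n'(D^n)D^n_{xx}$, so $\partial_{xx}D^+\ge j$ in distributions. Convolve this inequality in $x$ with the kernel $\kappa_\varepsilon(y)=\varepsilon^{-2}(\varepsilon-|y|)^+$. For rational $\varepsilon>0$ and a.e. $(t,x)$ with $x>\varepsilon$,
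$$
\frac{D^+(t,x+\varepsilon)-2D^+(t,x)+D^+(t,x-\varepsilon)}{\varepsilon^2}\ge\int j(t,x-y)\,\kappa_\varepsilon(y)\,dy.
$$
At a.e. point of $\mathcal Z$, we have $D=D_x=D_{xx}=0$, and $x$ is a Lebesgue point of both $D_{xx}(t,\cdot)$ and $j(t,\cdot)$. At such a point $D(t,x\pm\varepsilon)=o(\varepsilon^2)$. Letting $\varepsilon\to0$ gives $j\le0$. By (4.3), this says that $p[\ell_k]\ge\lambda p[1]$ on $\mathcal Z$.

We have verified (3.7), and (4.2) follows for all $k$.

*The limiting equation.* For $f\in C_c^\infty(\mathbb R^d)$, put
$$
\mathcal Lf=b\cdot\nabla f(\omega_t)+\tfrac12\operatorname{tr}\big(\Sigma\Sigma^\top\nabla^2f(\omega_t)\big).
$$
This is continuous in $(t,\omega,\ell)$ and has polynomial growth. For $s<s'$ and a bounded continuous function $\Phi$ of $\omega_{\cdot\wedge s}$,
$$
\mathsf E_n\big[\Phi\,(f(Z^n_{s'})-f(Z^n_s))\big]=\int\Phi\,1_{(s,s']}(t)\,\mathcal Lf\,d\eta_n.
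$$
The moment bounds allow us to pass to the limit. By (4.2), $\mathsf P$ solves the martingale problem for (2.1). It is therefore the law of a weak solution.

Each $p[1]$ is absolutely continuous, so we may modify $\lambda_k$ on a null set to make (2.3) hold everywhere. Finally, (4.1) follows from (4.3) and (3.3). $\square$

Equation (4.1) is the McKean–Vlasov formula that the particle method attempts to enforce. It reduces to (1.2) for the model (1.1).

### 4.2 Exactness

We use the parabolic maximum principle of Krylov (1976) in the following form; see also Lieberman (1996, Theorem 7.1). Let $g$ be continuous on a closed rectangle, with $g_t,g_x,g_{xx}\in L^2_{\rm loc}$ in its interior. Suppose that $g_t\le a\,g_{xx}+\beta g_x$ a.e., where $a$ and $\beta$ are bounded and measurable and $\inf a>0$. Then $g$ attains its maximum on the parabolic boundary.

Write $\tau^*=\min\{-C_x^*,\,1+C_x^*\}$ for the smaller of the two market tail probabilities at $(t,x)$.

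**Theorem 2.** *Take a solution from Theorem 1 and fix one smile. Suppose that $|r|\le\delta$ and that $\mathsf EN_t=1$ for all $t$; the latter is automatic if $r=0$. Let $u^0,u^1$ be Borel functions between positive constants such that, a.e. on $\mathcal D$,*
$$
p[v]\le u^0p[1],\qquad p[v+w]\ge u^1p[1],\tag{4.4}
$$
$$
\tfrac12\,x\,p^*\min\{\sigma^{*2}-u^0,\ u^1-\sigma^{*2}\}\ge\delta\,\tau^*.\tag{4.5}
$$
*Then the solution is exact for this smile, and (4.1) holds $p^*$-a.e.*

*Proof.* Differentiating $\mathsf EN_t=1$ gives $\mathsf E[r_tN_t]=0$. Thus
$$
e=\mathsf E[r_tN_t1_{\{X_t>x\}}]=-\mathsf E[r_tN_t1_{\{X_t\le x\}}].
$$
With $D=C^*-C$, it follows that a.e.
$$
|e|\le\delta\min\{-C_x,\,1+C_x\}\le\delta(\tau^*+|D_x|).
$$
On $\{D>0\}$ we have $\lambda=1$. There (3.2) and (4.4) give
$$
C_t\ge\tfrac12x^2u^1C_{xx}-\delta x(\tau^*+|D_x|),
$$
while (3.3) and (4.5) give $C_t^*\le\tfrac12x^2u^1C^*_{xx}-\delta x\tau^*$. Subtracting, we obtain
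$$
D_t\le\tfrac12x^2u^1D_{xx}+\delta x|D_x|\qquad\text{a.e. on }\{D>0\}.
$$
The function $y\mapsto(y^+)^3$ is convex, nondecreasing and $C^2$, and $D_x$ is bounded. Hence $g=(D^+)^3$ has the required Sobolev regularity and satisfies the same inequality a.e. on all of $\mathcal D$.

We have $D(0,\cdot)=0$. Both call prices lie in $[A_0-x,A_0]$ and are at most $K/x$. So $D\to0$ uniformly in $t$ as $x\to0$ and as $x\to\infty$. The maximum principle on expanding rectangles gives $D\le0$.

On $\{D<0\}$ we have $\lambda=0$. The same argument, applied to $-D$ with $u^0$ in place of $u^1$, gives $D\ge0$. $\square$

**Remark 1.** Condition (4.4) holds whenever $v\le u^0(t,X_t)$ and $v+w\ge u^1(t,X_t)$ along the solution. When $r=0$, we may take $u^0=u^1=\sigma^{*2}$. Together with (4.1), this shows that the solution is exact *if and only if*
$$
\mathsf E^N[v\mid x]\le\sigma^{*2}\le\mathsf E^N[v+w\mid x]\qquad p[1]\text{-a.e.}
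$$
In other words, mispricing occurs only if the classical calibration formula leaves $[0,1]$.

**Remark 2.** Suppose that the hypotheses of Theorem 2 hold for the scheme $Z^n$ itself. By (2.4), $\lambda^n=1$ where $D^n\ge n^{-1}+Kn^{-2}$, and $\lambda^n=0$ where $D^n\le-n^{-1}-Kn^{-2}$. The same proof, applied to $\pm D^n-n^{-1}-Kn^{-2}$, gives
$$
\sup_{\mathcal D}|C^n-C^*|\le n^{-1}+Kn^{-2}.
$$
The scheme involves no conditional expectations.

## 5 Path-Dependent Volatility

Let $M$ be the cumulative return and $V$ the cumulative realized variance, so that $S=S_0\exp(M-V/2)$. The path-dependent model is
$$
dM_t=\sqrt{\Lambda(t,S_t)}\,\varphi(t,M,V)\,dW_t,\qquad dV_t=\Lambda(t,S_t)\,\varphi(t,M,V)^2\,dt,\tag{5.1}
$$
with $M_0=V_0=0$. The functional $\varphi$ is allowed to be unbounded.

**Theorem 3.** *Let $\varphi$ be a regular functional of $(t,M,V)$ such that, for some $\varphi_0>0$,*
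$$
\varphi_0\le\varphi(t,M,V)\le K\Big(1+\sup_{s\le t}|M_s|+\sup_{s\le t}|V_s|^{1/2}\Big).\tag{5.2}
$$
*Let $\sigma^*$ be any Borel function between two positive constants. Then there are a bounded Borel function $\Lambda\ge0$ and a weak solution of (5.1) on $[0,T]$ that satisfy (1.2) $p^*$-a.e. The price $S$ is a martingale, and it has the same one-dimensional marginals as the local volatility model.*

*Proof. Step 1: bounded volatility.* For integers $n\ge\varphi_0$, put
$$
\varphi_n=\varphi\wedge n,\qquad a_n=n^{-2}\inf\sigma^{*2},\qquad a=1+\varphi_0^{-2}\sup\sigma^{*2}.
$$
Consider (5.1) with $\varphi_n$ in place of $\varphi$ and with leverage $a_n+\ell(a-a_n)$. This is a calibration family with $m=1$, $A=S$ and $N=1$. It satisfies
$$
v=a_n\varphi_n^2\le\inf\sigma^{*2},\qquad v+w=a\varphi_n^2\ge\sup\sigma^{*2}.
$$
Theorems 1 and 2 provide an exact solution $(M^n,V^n)$ with leverage $\Lambda_n\le a$.

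*Step 2: removing the truncation.* Let $J_t=1+\sup_{s\le t}|M_s^n|^2+V_t^n$. By (5.2), the instantaneous variance is at most $KJ_t$, uniformly in $n$. For $q\ge2$, the Burkholder–Davis–Gundy inequality gives
$$
\mathsf EJ_t^q\le K_q+K_q\int_0^t\mathsf EJ_s^q\,ds.
$$
By Gronwall's lemma, all moments of $J_T$ are bounded uniformly in $n$. In particular, the laws of $(M^n,V^n)$ are tight.

We apply Section 3.2 with
$$
\lambda^n=\Lambda_n/a,\qquad u_n=\ell a\varphi_n^2,\qquad v=0,\qquad w=a\varphi^2.
$$
Exactness and (3.2) show that
$$
p_n[1]=p^*,\qquad p_n[u_n]=\sigma^{*2}p^*\qquad\text{for every }n.
$$
Also, $S_t^n$ has the law of $Y_t$, which has all moments. Hence (S1)–(S4) hold along a subsequence. Since the two densities above do not depend on $n$,
$$
p[\ell]=\lim\lambda^np^*=\lambda\,p[1],\qquad p[\ell u]=\lim\lambda^n\sigma^{*2}p^*=\lambda\,p[u].
$$
Lemma 3 gives $\ell=\lambda(t,S_t)$ $\eta$-a.e.

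The martingale problem passes to the limit as in Theorem 1, because the coefficients converge uniformly on compact sets and are uniformly integrable. We obtain a weak solution of (5.1) with $\Lambda=a\lambda$. The marginals are preserved in the limit. Thus $S$ is a positive local martingale with constant mean, and hence a martingale. Finally, the identities $p[1]=p^*$ and $p[u]=\sigma^{*2}p^*$ are exactly (1.2). $\square$

**Remark 3.** With a floor, the volatility of Guyon and Lekeufack (2023) is
$$
\varphi=\max\Big\{\varphi_0,\ \beta_0+\beta_1R_1+\beta_2\sqrt{R_2^+}\Big\},
$$
where
$$
R_1(t)=R_1^0(t)+\int_0^tk_1(t-s)\,dM_s,\qquad R_2(t)=R_2^0(t)+\int_0^tk_2(t-s)\,dV_s.
$$
The continuous functions $R_i^0$ encode the history before time $0$. If $k_1,k_2\in C^1[0,T]$, integration by parts shows that $\varphi$ is regular and satisfies (5.2). Theorem 3 therefore covers the four-factor exponential kernels and the time-shifted power-law kernels, for all values of $\beta_0,\beta_1,\beta_2$. It also covers any continuous function of moving averages and running extrema that lies between two positive constants.

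## 6 Stochastic Rates and Coupled Smiles

In this section, each volatility $\varphi$ or $\varphi_i$ is a regular functional that does not depend on $\ell$ and lies between two positive constants. It may depend on the price paths and on any further components of $Z$ whose equations satisfy (A1). Each leverage function has the form $\Lambda=a^-+\lambda(a^+-a^-)$, with constants $0<a^-<a^+$.

### 6.1 Hybrid Models

Let $R_t$ be the short rate, let $R^0(t)$ be the market's instantaneous forward rate, and put $r=R-R^0$. Set
$$
A_t=e^{-\int_0^tR}S_t,\qquad N_t=e^{-\int_0^tr},\qquad dA_t/A_t=\sqrt{\Lambda(t,X_t)}\,\varphi_t\,dB_t.
$$
Then $X_t$ is a deterministic multiple of $S_t$, and $C(t,x)$ is the price of a call with a correspondingly rescaled strike. We assume that $r$ is regular with $|r|\le\delta$. We also assume that the rate model fits the initial curve, which means that $\mathsf EN_t=1$. Correlations between the stock, the volatility and the rate are arbitrary.

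Theorem 1 gives a solution calibrated up to saturation for every $\delta$. For exactness, let $\Gamma$ be the smallest constant such that $\tau^*\le\Gamma xp^*$ a.e. This constant depends on the market data alone.

**Corollary 1.** *If $\Gamma<\infty$ and $2\delta\Gamma<\inf\sigma^{*2}$, then the hybrid model has an exact weak solution. Its leverage lies between two positive constants and satisfies, $p^*$-a.e.,*
$$
\Lambda(t,x)\,\mathsf E^N[\varphi_t^2\mid x]=\sigma^*(t,x)^2-\frac{2\,\mathsf E[r_tN_t1_{\{X_t>x\}}]}{x\,p^*(t,x)}.\tag{6.1}
$$

*Proof.* Put $u^0=\inf\sigma^{*2}-2\delta\Gamma$ and $u^1=\sup\sigma^{*2}+2\delta\Gamma$. Choose $a^\pm$ so that $a^-\sup\varphi^2\le u^0$ and $a^+\inf\varphi^2\ge u^1$. Then (4.4) and (4.5) hold, and Theorem 2 applies. $\square$

Equation (6.1) is the hybrid calibration equation of Guyon and Henry-Labordère (2012). For a flat smile $\sigma^*\equiv\sigma$, the Gaussian Mills ratio gives $\Gamma=\sigma\sqrt{\pi T/2}$. The condition then reads $\delta\sqrt{2\pi T}<\sigma$. It does not restrict the range of $\varphi$.

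### 6.2 Leverage and Correlation Together

Now let interest rates vanish, and consider $q$ assets
$$
dS^i/S^i=\sigma_i\,dB^i,\qquad\sigma_i=\sqrt{\Lambda_i(t,S^i)}\,\varphi_i,\qquad d[B^i,B^j]=\rho_{ij}\,dt.
$$
The correlation matrix $\rho$ is used to fit one more smile. Its underlying has a variance that depends nonlinearly on all the unknown leverage functions. Assumption (A3) permits this, provided that we list this smile last.

For an *index* $I=\sum_ic_iS^i$ with $c_i>0$, take
$$
\rho=(1-\lambda(t,I))\,\rho^0+\lambda(t,I)\,\rho^1.
$$
Here $\rho^0\ne\rho^1$ are correlation matrices with $0\le\rho^0_{ij}\le\rho^1_{ij}$. For a *cross rate* $S^1/S^2$, take $q=2$ and
$$
\rho_{12}=\big(1-2\lambda(t,S^1/S^2)\big)\bar\rho,\qquad0<\bar\rho<1.
$$
Finally, put
$$
s_i^-=\inf\sigma_i^*\cdot\frac{\inf\varphi_i}{\sup\varphi_i},\qquad s_i^+=\sup\sigma_i^*\cdot\frac{\sup\varphi_i}{\inf\varphi_i}.
$$

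**Corollary 2.** *In both cases, for arbitrary market data, there is a weak solution that is exact for all $q$ individual smiles and calibrated up to saturation for the additional smile. For the cross rate, with market local volatility $\sigma^*_{12}$, suppose that*
$$
\max\{s_1^+-s_2^-,\ s_2^+-s_1^-\}<\inf\sigma^*_{12},\qquad\sup\sigma^*_{12}<s_1^-+s_2^-.\tag{6.2}
$$
*Then all three smiles are matched exactly when $\bar\rho$ is sufficiently close to $1$.*

*Proof.* We use the symmetric square root of $\rho$, which is continuous in $\rho$. For the index, let $\pi_i=c_iS^i/I$. Then
$$
v=\sum_{i,j}\pi_i\pi_j\sigma_i\sigma_j\rho^0_{ij}\ge\frac{\min_i\sigma_i^2}{q},\qquad w=\sum_{i,j}\pi_i\pi_j\sigma_i\sigma_j(\rho^1_{ij}-\rho^0_{ij})>0.
$$
For the cross rate, take $A=S^1/S^2_0$ and $N=S^2/S^2_0$. Then
$$
v=(\sigma_1-\sigma_2)^2+2(1-\bar\rho)\sigma_1\sigma_2,\qquad v+w=(\sigma_1+\sigma_2)^2-2(1-\bar\rho)\sigma_1\sigma_2.
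$$
In both cases we have a calibration family, so Theorem 1 applies. Choose $a_i^\pm$ such that
$$
a_i^-\sup\varphi_i^2\le\inf\sigma_i^{*2},\qquad a_i^+\inf\varphi_i^2\ge\sup\sigma_i^{*2}.
$$
By Theorem 2, each individual smile is exact.

Formula (4.1) now gives $\sigma_i^2=\sigma_i^{*2}\varphi_i^2/\mathsf E[\varphi_i^2\mid S_t^i]$. Hence $s_i^-\le\sigma_i\le s_i^+$ a.e. along the solution, whatever the value of $\bar\rho$. Under (6.2), for $\bar\rho$ close to $1$, it follows that $v\le\inf\sigma_{12}^{*2}$ and $v+w\ge\sup\sigma_{12}^{*2}$. Theorem 2 then applies to the cross rate as well. $\square$

## 7 Discussion

We have constructed global solutions to the calibration equations of path-dependent, hybrid and coupled multi-asset models. The argument needs no information about the law of the hidden factors, since Lemma 2 treats the entire past of the state as a weight. It also shows that the calibrating parameter does not oscillate along paths. This is what allows the parameter to enter the other coefficients nonlinearly.

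Several questions remain. Our solutions are weak, and we prove neither uniqueness nor regularity of the calibrating functions. In particular, a saturated solution does not exclude the existence of a different, exact one. For an index smile we give only the a posteriori criterion of Remark 1. The floor in Theorem 3 and the bound on the rate in Section 6.1 are used in the proofs, so an unfloored volatility and Gaussian short rates are not covered. Finally, (A3) orders the smiles, and overlapping indices whose variances depend on one another's parameters would require a further argument.
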